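\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title{Divide and Conquer in Optimal Transport\\ and the Bias of the Empirical Brenier Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The empirical optimal transport map built from $n$ observations in $\R^d$ has error at least of order $n^{-1/d}$, however smooth the true map is. We show that its bias is much smaller. If the Brenier map is bi-Lipschitz and of class $C^{1,\beta}$, $0<\beta\le 1$, then the absolute bias, integrated over any compact subset of the domain, is at most $n^{-(1+\beta)/d+o(1)}$. This exponent is sharp for $d\ge3$. It follows that the plain average of unregularized transport maps, computed on disjoint subsamples of $N$ observations, attains the minimax rate $N^{-(1+\beta)/(d+2\beta)+o(1)}$. For $d\ge3$ it therefore outperforms the map computed from all the data. With fewer subsamples the average is asymptotically normal at almost every point, and Hotelling's ellipsoid is a confidence region of nearly minimax size. This gives inference for Brenier maps on domains with boundary, in every dimension $d\ge2$, under an arbitrarily small amount of H\"older smoothness of the densities. The results cover the one-sample and the two-sample problem. The gain is accompanied by super-efficiency over the class of all bi-Lipschitz maps.
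\end{abstract}

\section{Introduction}

Let $Y_1,\dots,Y_N$ be independent observations from an unknown distribution $\nu$ on $\R^d$, $d\ge2$, and let $\mu$ be a distribution with a density on a convex set $\Omega$. The parameter of interest is the Brenier map $T$, the unique gradient of a convex function that pushes $\mu$ forward to $\nu$ \cite{Brenier}. When $\mu$ is a known reference distribution, $T$ is the multivariate quantile function of $\nu$ \cite{CGHH,GS}. In other applications $\mu$ is also known only through a sample; see \cite{BMW} for a survey.

The natural estimator is the Brenier map $\hat T_N$ from $\mu$ to the empirical distribution of the data. Like the isotonic least squares estimator, it is monotone and piecewise constant. If $T$ is bi-Lipschitz, its $L_2$ error is of order $N^{-1/d}$, up to a logarithm when $d=2$ \cite{MBNW1}. It cannot do better, because its values are data points. On the other hand, if $\nabla T$ is $\beta$-H\"older, the minimax rate is
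\begin{equation}\label{eq:minimax}
N^{-(1+\beta)/(d+2\beta)} .
\end{equation}
This rate is attained by wavelet and kernel methods \cite{HR,MBNW1}.

Less is known about inference. Manole, Balakrishnan, Niles-Weed and Wasserman \cite{MBNW2} prove a pointwise central limit theorem for a kernel plug-in estimator. They work on the flat torus, with $d\ge3$ and densities of H\"older smoothness greater than two, and they leave the planar case open apart from uniform distributions. On Euclidean domains there are limit theorems for the map to a target smoothed with a fixed kernel \cite{GSS}, for potentials in low dimension \cite{GMS} and for functionals \cite{Kono}. These do not give a confidence region for a value $T(x)$.

In this paper we approach both estimation and inference through an idea of Banerjee, Durot and Sen \cite{BDS}. They observed that if the bias of a slowly converging estimator is of smaller order than its standard deviation, then averaging over subsamples improves the rate and produces a normal limit with an estimable variance. They carried this out for isotonic regression on the line. For transport maps the procedure is as follows, with $N=m\times n$.
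\begin{enumerate}
\item Split $Y_1,\dots,Y_N$ into $m$ groups of size $n$.
\item Compute the Brenier map $\hat T_n^{(i)}$ from $\mu$ to the empirical distribution of the $i$th group.
\item Report the pooled estimator
\begin{equation}\label{eq:pooled}
\bar T=\frac1m\sum_{i=1}^m\hat T_n^{(i)} .
\end{equation}
\end{enumerate}
Averaging transport solutions over minibatches is a common way to save computation \cite{SSZM,Fatras}, and its accuracy is governed by the bias of a single batch. Convergence rates for expected minibatch plans were recently obtained for discrete targets \cite{BDN,Jeon}. For a continuous target, the only bound we know on the size of $\E\hat T_n-T$ in an $L_p$ norm is the bound $n^{-1/d}$ inherited from the risk. That bound leaves open whether pooling can help at all.

Our contributions are the following.
\begin{enumerate}
\item We determine the exponent of the bias. In $L_1$ on compact subsets of $\Omega$, the bias of $\hat T_n$ is at most $n^{-(1+\beta)/d+o(1)}$, and for $d\ge3$ no better exponent holds over the H\"older class. When $\nabla T$ is Lipschitz, the bias is thus essentially the square of the random error.

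\item We show that $\bar T$ attains the exponent in \eqref{eq:minimax}, although no smoothing or regularization enters its construction. This remains true when $\mu$ is replaced by an empirical distribution, in which case only finite linear programs are solved.

\item We construct asymptotically exact confidence ellipsoids for $T(x)$ at almost every $x$. In comparison with \cite{MBNW2}, the domain has a boundary, $d=2$ is included, and any positive H\"older exponent suffices. On the other hand, the theorem of \cite{MBNW2} holds at every point of the torus, whereas ours allows an exceptional set.

\item We show that the super-efficiency phenomenon of \cite{BDS} occurs here too. Over all bi-Lipschitz maps, pooling multiplies the maximal risk by at least $m^{1/d}$, up to logarithms, when $d\ge3$.
\end{enumerate}

Section~\ref{sec:bias} states the moment and bias bounds, and Section~\ref{sec:appl} applies them to sample-splitting. Section~\ref{sec:super} deals with lower bounds and super-efficiency, and Section~\ref{sec:concl} lists the limitations of the results. The proofs are in Section~\ref{sec:proofs}, except for the comparison of the one-sample and two-sample maps, which is in the Appendix. If $n$ does not divide $N$, the remaining observations are discarded.

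\section{The empirical transport map: uniform integrability and bias}\label{sec:bias}

Fix $d\ge2$, $\beta\in(0,1]$ and $\Lambda\ge2$. We use the following assumptions.
\begin{description}
\item[(T1)] $\Omega\subset\R^d$ is bounded, open and convex, with $C^\infty$ boundary. The distribution $\mu$ has a density $p$ on $\Omega$ which is positive and $\beta$-H\"older on $\bar\Omega$.
\item[(T2)] $\nu$ is the image of $\mu$ under $T=\nabla\varphi$, where $\varphi\in C^2(\Omega)$ and $\Lambda^{-1}I\le\nabla^2\varphi\le\Lambda I$.
\item[(T3)] $\|\nabla^2\varphi(x)-\nabla^2\varphi(z)\|\le\Lambda|x-z|^\beta$ for all $x,z\in\Omega$.
\end{description}
Assumption (T1) is in force throughout. We write $\cT_0$ for the class of maps satisfying (T2), and $\cT_\beta$ for those satisfying (T2) and (T3). If $\beta<1$ and $\nu$ also satisfies (T1) on its own domain, then $T\in\cT_\beta$ for some $\Lambda$ by the boundary regularity theory of \cite{CLW}. We do not, however, require the support of $\nu$ to be convex.

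Below, $K$ is a compact subset of $\Omega$, $n\ge3$, and
\[
r=r_n:=n^{-1/d}\log n .
\]
The letters $C,c$ denote positive constants which may change from line to line. They depend on $\mu,\beta,\Lambda$ and on the compact sets and exponents fixed in the statement at hand. They never depend on $T$ or on the sample sizes.

\subsection{The estimator}

Given $Y_1,\dots,Y_n$ and $\psi\in\R^n$, put $\varphi_\psi(x)=\max_{j}(x\cdot Y_j-\psi_j)$. Let $\hat\psi$ be a measurable choice of minimizer of
\begin{equation}\label{eq:dual}
\psi\mapsto\int\varphi_\psi\,d\mu+\frac1n\sum_{j=1}^n\psi_j .
\end{equation}
Define $\hat T_n(x)=Y_j$, where $j$ is the smallest index attaining the maximum in $\hat\varphi(x):=\varphi_{\hat\psi}(x)$. The first order conditions say that each cell $C_j=\{x\in\Omega:\hat T_n(x)=Y_j\}$ has $\mu$-measure $1/n$. Since $\hat T_n=\nabla\hat\varphi$ almost everywhere, it is the Brenier map from $\mu$ to the empirical distribution.

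\subsection{Moments and bias}

The normal limit requires slightly more than a second moment, which the first result supplies.

\begin{theorem}\label{thm:moment}
There is a $\delta\in(0,1]$, depending only on $\mu$ and $\Lambda$, such that for all $T\in\cT_0$,
\[
\E\int_\Omega|\hat T_n(x)-T(x)|^{2+\delta}dx\le Cr_n^{2+\delta}.
\]
\end{theorem}

The next theorem is the main result of the paper.

\begin{theorem}\label{thm:bias}
For every $\zeta>0$ and all $T\in\cT_\beta$,
\[
\int_K\big|\E\hat T_n(x)-T(x)\big|\,dx\le Cn^{-(1+\beta)/d+\zeta}.
\]
\end{theorem}

\begin{remark}[Outline of the argument]
Fast rates for potentials, such as those of \cite{GMS}, cannot by themselves give Theorem~\ref{thm:bias}, because an oscillation of height $r^2$ and wavelength $r$ has a gradient of size $r$. We must exclude such oscillations from $\E\hat\varphi-\varphi$.

The bias bound of \cite{BDS} combines an exact symmetry, the reflection of Brownian motion, with the stability of a maximizer under a small change of the criterion. Our symmetry is the invariance of the sample under flows that preserve $\mu$. Such a flow changes the transport cost by a small relative amount, and we show that the optimal map is stable under this change. It follows that the law of $\hat T_n(x)-T(x)$ varies slowly with $x$. Conservation of mass then forces the bias to be nearly divergence-free. Since it is also a gradient, it is small. A comparison of neighbouring locations is likewise the basis of the sharp isotonic bias bound in \cite{Dai}.
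\end{remark}

\section{Applications to sample-splitting}\label{sec:appli}

\subsection{The one-sample problem}

\begin{theorem}\label{thm:risk}
For every $\zeta>0$, all $m\ge1$ and all $T\in\cT_\beta$,
\[
\E\int_K|\bar T-T|\,dx\le C\big(r_nm^{-1/2}+n^{-(1+\beta)/d+\zeta}\big).
\]
In particular, if $m\asymp n^{2\beta/d}$, then
\begin{equation}\label{eq:rate}
\E\int_K|\bar T-T|\,dx\le CN^{-(1+\beta)/(d+2\beta)+\zeta}.
\end{equation}
\end{theorem}

\begin{remark}[Comparison with the global estimator]
Since $\nu$ has a bounded density, $\E|\hat T_N(x)-T(x)|\ge\E\min_j|Y_j-T(x)|\ge cN^{-1/d}$ for every $x$. For $d\ge3$ we have $(1+\beta)/(d+2\beta)>1/d$. Pooling then improves on $\hat T_N$ by a power of $N$ at every $T\in\cT_\beta$.
\end{remark}

For inference we take somewhat fewer subsamples. Let $\Gamma_n(x)$ be the covariance matrix of $\hat T_n(x)$, and let $\hat\Gamma(x)$ be the sample covariance matrix of $\hat T_n^{(1)}(x),\dots,\hat T_n^{(m)}(x)$.

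\begin{theorem}\label{thm:clt}
Let $T\in\cT_\beta$, and suppose that $m=m_n$ satisfies $n^{\kappa}\le m\le n^{2\beta/d-\kappa}$ for some $\kappa>0$. There are sets $K_n\subset K$, with Lebesgue measure $|K\setminus K_n|\le Cn^{-c}$, such that for every sequence $x=x_n\in K_n$, as $n\to\infty$,
\begin{align}
\sqrt m\,\Gamma_n(x)^{-1/2}\big(\bar T(x)-T(x)\big)&\stackrel{d}{\to}N(0,I),\label{eq:clt}\\
m\big(\bar T(x)-T(x)\big)^\top\hat\Gamma(x)^{-1}\big(\bar T(x)-T(x)\big)&\stackrel{d}{\to}\chi^2_d,\label{eq:hotelling}
\end{align}
and $\|\hat\Gamma(x)\|^{1/2}=O_P(n^{-1/d+\kappa})$. If $n$ runs through the powers of two, these conclusions hold at almost every fixed $x\in\Omega$.
\end{theorem}

\begin{remark}[Confidence regions]
By \eqref{eq:hotelling}, the ellipsoid
\[
\big\{y:\ m(\bar T(x)-y)^\top\hat\Gamma(x)^{-1}(\bar T(x)-y)\le\chi^2_{d,1-\alpha}\big\}
\]
covers $T(x)$ with probability tending to $1-\alpha$. It requires no estimate of a density or of $\nabla T$. For $m=\lfloor n^{2\beta/d-\kappa}\rfloor$ its diameter is $O_P(N^{-(1+\beta)/(d+2\beta)+3\kappa/2})$, where $\kappa$ may be taken arbitrarily small.
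\end{remark}

\subsection{The two-sample problem}

Now suppose that $\mu$ is unknown, and that we observe $X_1,\dots,X_M$ i.i.d.\ from $\mu$, independently of the $Y_j$'s. Let $\mu^X$ be their empirical distribution. Replacing $\mu$ by $\mu^X$ in \eqref{eq:dual} gives the dual of a finite transport problem. Let $\check\psi$ be any measurable choice of minimizer, and define $\check T_n$ from $\check\psi$ as before. Maps built from discrete dual solutions are also studied in \cite{CPP}.

\begin{proposition}\label{prop:two}
Let $T\in\cT_0$, $M\ge n$ and $\tau=(n/M)^{1/2}\log M$. If $\tau\le c$, then
\[
\E\int_\Omega|\check T_n-\hat T_n|\,dx\le Cr_n\tau .
\]
\end{proposition}

We split only the $Y_j$'s and match each group with the whole of the $X$ sample.

\begin{theorem}\label{thm:two}
Let $T\in\cT_\beta$, and compute $\bar T$ and $\hat\Gamma$ from $\check T_n^{(1)},\dots,\check T_n^{(m)}$.
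\begin{enumerate}
\item If $M\ge N$ and $m\asymp n^{2\beta/d}$, then \eqref{eq:rate} holds.
\item If $m$ and $\kappa$ are as in Theorem~\ref{thm:clt} and $M=M_n\ge Nn^{\kappa}$, then all conclusions of that theorem hold.
\end{enumerate}
\end{theorem}

With two samples of equal size, the condition in the second part is met by using a fraction $n^{-\kappa}$ of the $Y$ sample. This costs an arbitrarily small power of $N$ in the diameter of the ellipsoid.

\section{Optimality and the super-efficiency phenomenon}\label{sec:super}

\begin{theorem}\label{thm:lower}
Let $K$ have nonempty interior and let $s\in\{0,\beta\}$.
\begin{enumerate}
\item For $N$ large, every estimator $T^*$ based on $Y_1,\dots,Y_N$ and knowledge of $\mu$ satisfies
\[
\sup_{T\in\cT_s}\E\int_K|T^*-T|\,dx\ge cN^{-(1+s)/(d+2s)}.
\]
\item If $d\ge3$, then for $n$ large,
\[
\sup_{T\in\cT_s}\int_K|\E\hat T_n-T|\,dx\ge c\,n^{-(1+s)/d}(\log n)^{-C}.
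\]
\end{enumerate}
\end{theorem}

The first part is the $L_1$ version of the lower bound in \cite{HR}. With $s=\beta$, the theorem shows that the exponent in \eqref{eq:rate} cannot be improved, and that for $d\ge3$ the same is true of Theorem~\ref{thm:bias}.

With $s=0$ it exhibits the cost of pooling. The bias of $\bar T$ is that of $\hat T_n$, so for $d\ge3$,
\[
\sup_{T\in\cT_0}N^{1/d}\,\E\int_K|\bar T-T|\,dx\ge\frac{c\,m^{1/d}}{(\log n)^{C}},
\qquad
\sup_{T\in\cT_0}N^{1/d}\,\E\int_K|\hat T_N-T|\,dx\le C\log N .
\]
The second inequality follows from Theorem~\ref{thm:moment}. Thus the choice of $m$ that gains a power of $N$ on $\cT_\beta$ loses a power of $N$ in the worst case over $\cT_0$.

\section{Conclusion}\label{sec:concl}

The error of the empirical Brenier map at a smooth truth is almost entirely variance, and averaging over subsamples removes enough of it to reach the minimax exponent. Our results have three limitations. The bias and risk bounds are in $L_1$, away from the boundary, and lose an arbitrarily small power of $n$. The limit theorem allows an exceptional set of points. Finally, our two-sample scheme matches a small batch with a large one. We do not know the order of the bias when two batches of equal size are matched, because the stability argument below integrates over a continuous source.

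\section{Proofs of the main results}\label{sec:proofs}

\subsection{Preliminaries}

Since $p$ is bounded above and below, we pass freely between $dx$ and $d\mu$ in integrals of nonnegative functions. By convexity, $|B(x,t)\cap\Omega|\ge ct^d$ for $x\in\Omega$ and $t\le C$. By (T2),
\begin{equation}\label{eq:bilip}
(T(x)-T(z))\cdot(x-z)\ge\Lambda^{-1}|x-z|^2,\qquad|T(x)-T(z)|\le\Lambda|x-z| .
\end{equation}
The points $Z_j=T^{-1}(Y_j)$ are i.i.d.\ from $\mu$. Let $\mu_n$ be their empirical distribution, and put
\[
S=T^{-1}\circ\hat T_n,\qquad R(x)=|S(x)-x|,\qquad u=\hat\varphi-\varphi .
\]
Then $|\hat T_n-T|\le\Lambda R$, and $\nabla u=\hat T_n-T$ almost everywhere. Define
\[
D(x,z)=\varphi(x)-\varphi(z)-T(z)\cdot(x-z),
\]
which lies between $|x-z|^2/(2\Lambda)$ and $\Lambda|x-z|^2/2$. This cost differs from $-x\cdot T(z)$ by a function of $x$ plus a function of $z$. Hence $S$ minimizes $\int D(x,S(x))\,d\mu$ among maps pushing $\mu$ to $\mu_n$.

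Let $W$ be the $\infty$-Wasserstein distance between $\mu$ and $\mu_n$, and let $\pi_0$ be a coupling of these measures under which $|x-z|\le W$. We use Theorem 1.1 of \cite{GTS}. For a density bounded above and below on a bounded connected Lipschitz domain, it gives $W\le Cn^{-1/d}(\log n)^{3/4}$ outside an event of probability $O(n^{-2})$. Therefore
\begin{equation}\label{eq:W}
\E W^3\le Cr^3 .
\end{equation}

Call a subset of $\Omega\times\Omega$ \emph{monotone} if $(T(z)-T(z_0))\cdot(x-x_0)\ge0$ for any two of its points $(x,z)$ and $(x_0,z_0)$. For any $\psi$, the pairs $(x,Z_j)$ such that $j$ attains the maximum in $\varphi_\psi(x)$ form a monotone set. In particular the graph of $S$ is monotone. The first lemma is a standard consequence of monotonicity; compare \cite{GO}.

\begin{lemma}\label{lem:spread}
Let $c_0=1/(64\Lambda^2)$. Let $(x_0,z_0)$ and $(x,z)$ belong to a monotone set, and put $\rho=|z_0-x_0|$. If $|x-(x_0+z_0)/2|\le c_0\rho$, then $|z-x|\ge c_0\rho$.
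\end{lemma}

\begin{proof}
We have $\rho/4\le|z_0-x|\le\rho$ and $|(x-x_0)-(z_0-x)|\le2c_0\rho$. By \eqref{eq:bilip},
\[
(T(z_0)-T(x))\cdot(x-x_0)\ge\frac{\rho^2}{16\Lambda}-2\Lambda c_0\rho^2=\frac{\rho^2}{32\Lambda}.
\]
By monotonicity the same lower bound holds for $(T(z)-T(x))\cdot(x-x_0)$, and this quantity is at most $\Lambda|z-x|\rho$.
\end{proof}

Thus $R\ge cR(x_0)$ on a subset of $B(x_0,R(x_0))$ of volume at least $cR(x_0)^d$. Let $\cM$ be the centred Hardy--Littlewood maximal operator on $\R^d$, with functions on $\Omega$ extended by zero. For each $L>0$ we obtain
\begin{equation}\label{eq:max}
\cM R(x)\ge c_LR(x_0)\qquad\text{if }x_0\in\Omega,\ x\in\R^d,\ |x-x_0|\le LR(x_0).
\end{equation}

The second lemma says that a nearly maximizing slope is close, on average, to the maximizing one. Related estimates for convex functions appear in \cite{CDM}.

\begin{lemma}\label{lem:convex}
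Let $\cJ$ be a set of indices such that $\{Y_j:j\in\cJ\}$ has diameter at most $L$, and put $g(x)=\max_{j\in\cJ}(x\cdot Y_j-\psi_j)$. Let $Q$ be an axis-parallel cube of side $\ell$, and let $t>0$. There is a function $H\ge0$ with $\int_QH\le dtL\ell^{d-1}$ and the following property. If $i\in\cJ$ attains the maximum at $x$, and $j\in\cJ$ falls short of it by $\sigma$, then
\[
|Y_j-Y_i|\le H(x)+d\sigma/t .
\]
\end{lemma}

\begin{proof}
For a coordinate vector $e$, let $\delta_e(x)=g(x+te)+g(x-te)-2g(x)\ge0$. We have
\[
g(x\pm te)\ge g(x)-\sigma\pm te\cdot Y_j,\qquad g(x\mp te)\ge g(x)\mp te\cdot Y_i .
\]
Adding these gives $t|e\cdot(Y_j-Y_i)|\le\delta_e(x)+\sigma$. The integral of $\delta_e$ along a line parallel to $e$ equals $t^2$ times the total increase of the slope of $g$ on that line, so it is at most $t^2L$. Take $H=\sum_e\delta_e/t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:moment}}

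We use the method of Lipschitz truncation \cite{AF,Lewis}. Put $f=W+\cM R$. We first check that
\begin{equation}\label{eq:doubling}
f(z)\le C_1f(x)\qquad\text{if }|x-z|\le W,
\end{equation}
for a constant $C_1\ge1$. Averages of $R$ over balls $B(z,t)$ with $t\ge W$ are at most $2^d\cM R(x)$. Those with $t<W$ are at most $\sup_{B(x,2W)}R$, which is at most $Cf(x)$ by \eqref{eq:max}. This proves \eqref{eq:doubling}.

We need two properties of $u$. By convexity, $\hat\varphi(S(x))-\hat\varphi(x)\ge T(S(x))\cdot(S(x)-x)$, so
\begin{equation}\label{eq:gain}
u(S(x))-u(x)\ge D(x,S(x))\ge R(x)^2/(2\Lambda).
\end{equation}
Next, on the convex set $\Omega\cap B(x,2|x-z|)$, the deviation of $u$ from its mean at a point $y$ is at most $C\int|\nabla u(y')||y-y'|^{1-d}dy'$, with the integral over that set \cite[Lemma 7.16]{GT}. Bounding this integral by the maximal function at $y=x$ and at $y=z$ gives
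\begin{equation}\label{eq:haj}
|u(x)-u(z)|\le C|x-z|\,(f(x)+f(z)),\qquad x,z\in\Omega .
\end{equation}

Fix $\lambda>0$, and let $G=\{x\in\Omega:f(x)\le\lambda\}$ and $E=\{x\in\Omega:f(x)>\lambda/C_1\}$. By \eqref{eq:haj}, the restriction of $u$ to $G$ has a $C\lambda$-Lipschitz extension $u_\lambda$; take $u_\lambda=0$ if $G$ is empty. The function $g=u-u_\lambda$ vanishes on $G$. Since $S$ and $\pi_0$ both couple $\mu$ with $\mu_n$,
\[
\int\{g(S(x))-g(x)\}\,d\mu(x)=\int\{g(z)-g(x)\}\,d\pi_0(x,z).
\]
By \eqref{eq:doubling} and \eqref{eq:haj}, the integrand on the right vanishes unless $x\in E$, and there it is at most $CWf(x)$. The integrand on the left vanishes if both $x$ and $S(x)$ lie in $G$. The remaining $x$ have measure at most $\mu(G^c)+\mu_n(G^c)\le2\mu(E)$, again by \eqref{eq:doubling}. For these $x$, \eqref{eq:gain} shows that the integrand is at least
\[
\frac{R^2}{2\Lambda}-C\lambda R\ge\frac{R^2}{4\Lambda}-C\lambda^2 .
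\]
Hence
\[
\int_{\{f>\lambda\}}R^2\,d\mu\le C\lambda^2\mu(f>\lambda/C_1)+CW\int_{\{f>\lambda/C_1\}}f\,d\mu .
\]
Multiply by $\delta\lambda^{\delta-1}$ and integrate over $\lambda>0$. With $C$ independent of $\delta\in(0,1]$, this gives
\[
\int R^2f^\delta d\mu\le C\delta\int f^{2+\delta}d\mu+CW\int f^{1+\delta}d\mu .
\]
We have $W\le f$, and $R\le f$ almost everywhere. By the maximal theorem,
\[
\int f^{2+\delta}d\mu\le CW^{2+\delta}+C\int R^{2+\delta}d\mu\le C\delta\int f^{2+\delta}d\mu+CW\int f^{1+\delta}d\mu .
\]
Choose $\delta$ with $C\delta\le1/2$. Since $f$ is bounded, the first term on the right can be absorbed, and H\"older's inequality yields
\begin{equation}\label{eq:meyers}
\|R\|_{L_{2+\delta}(\mu)}\le\|f\|_{L_{2+\delta}(\mu)}\le CW .
\end{equation}
The theorem follows from \eqref{eq:W}. \qed

\subsection{Proof of Theorem~\ref{thm:bias}}

We may assume that $n$ is large. We may also assume $\beta<1$, because the assumptions for $\beta=1$ imply those for every smaller exponent, with a larger $\Lambda$, and $\zeta$ is arbitrary.

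\subsubsection{Stability under measure-preserving deformations}

Let $\Phi$ be a $C^1$ diffeomorphism of $\Omega$ that preserves $\mu$. Let $S'$ be constructed in the same way as $S$, from the points $\Phi(Z_1),\dots,\Phi(Z_n)$. Then $S'$ has the same distribution as $S$. Put $\tilde S=\Phi^{-1}\circ S'\circ\Phi$ and $\tilde R=|\tilde S-\id|$.

\begin{lemma}\label{lem:stab}
Suppose that $|\Phi-\id|^\beta\le\eps$ and $\|\nabla\Phi-I\|\le\eps$ on $\Omega$, where $0<\eps\le1/2$. Then, with $w=r+R+\tilde R$,
\[
\int w\,|\tilde S-S|\,d\mu\le C\eps\int w^2d\mu,\qquad\text{and}\qquad\E\int w^2d\mu\le Cr^2 .
\]
\end{lemma}

\begin{proof}
The function $\tilde R$ is within a factor two of $|S'-\id|\circ\Phi$. So the second assertion follows from \eqref{eq:meyers} and \eqref{eq:W}. For the same reason, and because $\Phi$ is bi-Lipschitz, $\tilde R\ge c\tilde R(x_0)$ on a subset of $B(x_0,C\tilde R(x_0))$ of volume at least $c\tilde R(x_0)^d$. Hence \eqref{eq:max} also holds for $\tilde R$.

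Write $\Delta=|\tilde S-S|$. Both $S$ and $\tilde S$ push $\mu$ to $\mu_n$, and among such maps $\tilde S$ is optimal for the cost $\tilde D(x,z)=D(\Phi(x),\Phi(z))$. If $\tilde S(x)=Z_j$, let
\[
\sigma(x)=\hat\varphi(x)-(x\cdot Y_j-\hat\psi_j)\ge0 .
\]
Using first the equality of the image measures and then the optimality of $\tilde S$, we get
\[
\int\sigma\,d\mu=\int\{D(x,\tilde S(x))-D(x,S(x))\}\,d\mu
\le\int\{(D-\tilde D)(x,\tilde S(x))-(D-\tilde D)(x,S(x))\}\,d\mu .
\]
The gradients of the two costs in $z$ are
\[
\nabla^2\varphi(z)(z-x)\qquad\text{and}\qquad\nabla\Phi(z)^\top\nabla^2\varphi(\Phi(z))\,(\Phi(z)-\Phi(x)).
\]
By (T2) and (T3) they differ by at most $C\eps|z-x|$. On the segment from $S(x)$ to $\tilde S(x)$ we have $|z-x|\le w(x)$. Therefore
\begin{equation}\label{eq:slack}
\int\sigma\,d\mu\le C\eps\int w\Delta\,d\mu .
\end{equation}

We now bound $w\Delta$ in terms of $\sigma$. For $\lambda\in2^{\mathbb Z}$, let $E_\lambda=\{\lambda/2<w\le\lambda\}$, which is empty if $\lambda<r$. Tile $\R^d$ by cubes of side $\lambda$, and let $N_\lambda$ be the number of cubes that meet $E_\lambda$. For such a cube $Q$, take $\cJ=\{j:\mathrm{dist}(Z_j,Q)\le\lambda\}$. The corresponding $Y_j$'s form a set of diameter at most $C\lambda$. For $x\in E_\lambda\cap Q$, the indices of both $S(x)$ and $\tilde S(x)$ lie in $\cJ$. Lemma~\ref{lem:convex} with $\psi=\hat\psi$ and $t=L\eps\lambda$ gives, for any $L>0$,
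\[
\int_{E_\lambda\cap Q}w\Delta\,d\mu\le CL\eps\lambda^{d+2}+\frac{C}{L\eps}\int_{E_\lambda\cap Q}\sigma\,d\mu .
\]
Sum over $Q$ and $\lambda$, apply \eqref{eq:slack}, and take $L$ to be a large constant. After absorbing the last term we obtain
\[
\int w\Delta\,d\mu\le C\eps\sum_\lambda\lambda^{d+2}N_\lambda .
\]
The terms with $r\le\lambda\le6r$ contribute at most $Cr^2$ to the sum. If $\lambda>6r$, then at each point of $E_\lambda$ one of $R$ and $\tilde R$ exceeds $\lambda/6$. By \eqref{eq:max}, $\cM(R+\tilde R)\ge c\lambda$ on every cube that meets $E_\lambda$. So these terms contribute at most
\[
\sum_\lambda\lambda^2\,|\{\cM(R+\tilde R)\ge c\lambda\}|\le C\int_{\R^d}\{\cM(R+\tilde R)\}^2\le C\int w^2d\mu .\qedhere
\]
\end{proof}

\subsubsection{The law of the displacement varies slowly}

We change coordinates so that $\mu$ becomes uniform. By Theorem 1 of \cite{DM}, under (T1) with $\beta<1$ there is a diffeomorphism $\Theta$ of $\bar\Omega$, with $\Theta$ and $\Theta^{-1}$ in $C^{1,\beta}(\bar\Omega)$, that pushes the uniform distribution on $\Omega$ to $\mu$. Put
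\[
\xi(x)=\Theta^{-1}(S(\Theta(x)))-x,\qquad\bar\xi(x)=\E\xi(x).
\]
Then $x+\xi(x)\in\Omega$ and $\E\int_\Omega|\xi|^2\le Cr^2$. The map $\id+\xi$ pushes the uniform distribution to the empirical distribution of $n$ uniform points. Hence, for bounded measurable $g$,
\begin{equation}\label{eq:mass}
\E\int_\Omega\{g(x+\xi(x))-g(x)\}\,dx=0 .
\end{equation}

\begin{lemma}\label{lem:shift}
For each compact $K'\subset\Omega$ there is an $\ell_*>0$ with the following property. If $|y|\le\ell_*$, then $K'+y\subset\Omega$, and there is a random field $\xi'$, distributed as $\xi$, such that
\[
\E\int_{K'}\big(r+|\xi(x)|+|\xi'(x+y)|\big)\,|\xi'(x+y)-\xi(x)|\,dx\le C|y|^\beta r^2 .
\]
In particular,
\begin{equation}\label{eq:shiftmean}
\int_{K'}|\bar\xi(x+y)-\bar\xi(x)|\,dx\le C|y|^\beta r .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\Omega)$ equal one near $K'$, and define a vector field by
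\[
v_i(x)=\frac1{d-1}\sum_{k=1}^d\frac{\partial}{\partial x_k}\big\{\chi(x)(y_ix_k-y_kx_i)\big\}.
\]
It is divergence-free by antisymmetry, it equals $y$ near $K'$, and $\|v\|_{C^1}\le C|y|$. For small $|y|$, its flow at time one is therefore a volume-preserving diffeomorphism $F$ of $\Omega$ with $\|F-\id\|_{C^1}\le C|y|$ and $F(x)=x+y$ on $K'$.

The map $\Phi=\Theta\circ F\circ\Theta^{-1}$ preserves $\mu$ and satisfies the hypotheses of Lemma~\ref{lem:stab} with $\eps=C|y|^\beta$. Define $\xi'$ and $\tilde\xi$ from $S'$ and $\tilde S$ as $\xi$ is defined from $S$. The identity $S'\circ\Phi=\Phi\circ\tilde S$ becomes
\[
F(x)+\xi'(F(x))=F(x+\tilde\xi(x)).
\]
Thus $|\xi'(x+y)-\tilde\xi(x)|\le C|y||\tilde\xi(x)|$ on $K'$. Since $\Theta$ is bi-Lipschitz, the assertion follows from Lemma~\ref{lem:stab}.
\end{proof}

\subsubsection{The mean displacement is nearly divergence-free}

For $g\in C^1(\bar\Omega)$, put $B_g(x,a)=g(x+a)-g(x)-\nabla g(x)\cdot a$. By \eqref{eq:mass},
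\begin{equation}\label{eq:Psi}
\Psi(g):=-\int_\Omega\nabla g\cdot\bar\xi\,dx=\E\int_\Omega B_g(x,\xi(x))\,dx .
\end{equation}
Writing $[\,\cdot\,]_s$ for the $s$-H\"older seminorm, Taylor's formula gives
\begin{equation}\label{eq:taylor}
|\Psi(g)|\le C[\nabla g]_s\,r^{1+s},\qquad0<s\le1 .
\end{equation}
For test functions supported in the interior, Lemma~\ref{lem:shift} allows us to dispense with the H\"older seminorm.

\begin{lemma}\label{lem:div}
Let $K_1\subset\Omega$ be compact. If $g\in C^1(\R^d)$ is supported in $K_1$, then $|\Psi(g)|\le C\|\nabla g\|_\infty r^{1+\beta}$.
\end{lemma}

\begin{proof}
Choose $a_0\in(0,1)$ so that the closed $3a_0$-neighbourhood $K'$ of $K_1$ lies in $\Omega$. Take $\ell_*\le a_0$ from Lemma~\ref{lem:shift}. Let $h$ be supported within distance $a_0$ of $K_1$, let $|y|\le\ell_*$, and put $h_y=h(\cdot+y)$. For $h\in C^1$, the first expression in \eqref{eq:Psi} and \eqref{eq:shiftmean} give
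\begin{equation}\label{eq:first}
|\Psi(h)-\Psi(h_y)|=\Big|\int_{K'}\nabla h(x+y)\cdot\{\bar\xi(x+y)-\bar\xi(x)\}\,dx\Big|\le C\|\nabla h\|_\infty|y|^\beta r .
\end{equation}
For $h\in C^2$ we use the second expression:
\[
\Psi(h)-\Psi(h_y)=\E\int_{\Omega-y}B_{h_y}(x,\xi'(x+y))\,dx-\E\int_\Omega B_{h_y}(x,\xi(x))\,dx .
\]
A point $x\notin K'$ is at distance at least $a_0$ from the support of $h_y$, so there $|B_{h_y}(x,a)|\le\|h\|_\infty|a|^2/a_0^2$. For $x\in K'$ we use
\[
|B_{h_y}(x,a)-B_{h_y}(x,a')|\le\|\nabla^2h\|_\infty(|a|+|a'|)|a-a'|
\]
and Lemma~\ref{lem:shift}. The result is
\begin{equation}\label{eq:second}
|\Psi(h)-\Psi(h_y)|\le Cr^2\big(\|\nabla^2h\|_\infty|y|^\beta+\|h\|_\infty\big).
\end{equation}

Now let $\|\nabla g\|_\infty=1$, and let $\omega_\ell$ be a standard mollifier supported in $B(0,\ell)$. Put $\ell_i=2^ir$ for $0\le i\le I$, where $I$ is the largest index with $\ell_I\le\ell_*/2$. Define $g_0=g*\omega_{\ell_0}$ and $g_{i+1}=g_i*\omega_{\ell_{i+1}}$. These functions are supported within distance $a_0$ of $K_1$, and they satisfy $\|g_i\|_\infty\le C$ and $\|\nabla^2g_i\|_\infty\le C/\ell_i$.

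A convolution is an average of translates. We may therefore apply \eqref{eq:first} to $g-g_0$, \eqref{eq:second} to each $g_i-g_{i+1}$, and \eqref{eq:taylor} with $s=1$ to $g_I$. Since $\beta<1$ and $\ell_i\le1$,
\[
|\Psi(g)|\le Cr^{1+\beta}+Cr^2\sum_{i<I}\ell_i^{\beta-1}+Cr^2\le Cr^{1+\beta}.\qedhere
\]
\end{proof}

\subsubsection{Completion of the proof}

The last step is a linearization to an elliptic equation, in the spirit of \cite{AST,MBNW2}. Fix $x_*\in\Omega$ and put $b(x)=\E\{u(\Theta(x))-u(x_*)\}$. This function is Lipschitz, and by Fubini's theorem
\begin{equation}\label{eq:gradb}
\nabla b(x)=\nabla\Theta(x)^\top(\E\hat T_n-T)(\Theta(x))\qquad\text{almost everywhere.}
\end{equation}
We have $\hat T_n(\Theta(x))=(T\circ\Theta)(x+\xi(x))$, and $T\circ\Theta$ is of class $C^{1,\beta}$. A Taylor expansion gives
\begin{equation}\label{eq:linear}
\int_\Omega|A\nabla b-\bar\xi|\,dx\le C\,\E\int_\Omega|\xi|^{1+\beta}dx\le Cr^{1+\beta},
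\qquad A:=\{\nabla\Theta^\top(\nabla^2\varphi\circ\Theta)\nabla\Theta\}^{-1}.
\end{equation}
The matrix field $A$ is symmetric, uniformly elliptic and $\beta$-H\"older, with bounds that do not depend on $T\in\cT_\beta$.

We recall the classical estimates for the conormal problem with such coefficients on a smooth domain; see \cite[Chapter 3]{Tro}, and also \cite{BW} for (E1). Given a vector field $F\in C^{0,\beta}(\bar\Omega)$, let $h\in H^1(\Omega)$ be the solution with mean zero of
\begin{equation}\label{eq:conormal}
\int_\Omega A\nabla h\cdot\nabla\eta\,dx=\int_\Omega F\cdot\nabla\eta\,dx\qquad\text{for all }\eta\in H^1(\Omega).
\end{equation}
Then the following hold.
\begin{description}
\item[(E1)] $\|\nabla h\|_{L_q}\le C_q\|F\|_{L_q}$ for $2\le q<\infty$.
\item[(E2)] $\|h\|_{C^{1,\beta}(\bar\Omega)}\le C\|F\|_{C^{0,\beta}(\bar\Omega)}$.
\item[(E3)] If $F$ vanishes outside a compact set $K_0\subset\Omega$, and $\theta\in C_c^\infty(\Omega)$ equals one near $K_0$, then $\|(1-\theta)h\|_{C^{1,\beta}(\bar\Omega)}\le C_{K_0,\theta}\|F\|_{L_2}$.
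\end{description}

Let $F_0=\bar\xi/|\bar\xi|$ on $\Theta^{-1}(K)\cap\{\bar\xi\ne0\}$, and $F_0=0$ elsewhere. Take $F=A\,(F_0*\omega_r)$. For large $n$, this field is supported in a fixed compact set $K_0\subset\Omega$. It satisfies $\|F\|_\infty\le C$ and $\|F\|_{C^{0,\beta}}\le Cr^{-\beta}$. Comparing $\nabla h(x)$ with its average over $B(x,r)\cap\Omega$, we get from (E1) and (E2)
\[
\|\nabla h\|_\infty\le Cr^{-d/q}\|\nabla h\|_{L_q}+r^\beta[\nabla h]_\beta\le Cr^{-d/q}.
\]
Now apply in turn \eqref{eq:shiftmean}, \eqref{eq:linear}, \eqref{eq:conormal} with $\eta=b$, and \eqref{eq:linear} again:
\begin{align*}
\int_{\Theta^{-1}(K)}|\bar\xi|\,dx&=\int(F_0*\omega_r)\cdot\bar\xi\,dx+O(r^{1+\beta})=\int F\cdot\nabla b\,dx+O(r^{1+\beta})\\
&=\int\nabla h\cdot A\nabla b\,dx+O(r^{1+\beta})=-\Psi(h)+O(r^{1+\beta-d/q}).
\end{align*}
Fix $\theta$ as in (E3). Since $h$ has mean zero, $\|\nabla(\theta h)\|_\infty\le C\|\nabla h\|_\infty$, so Lemma~\ref{lem:div} gives $|\Psi(\theta h)|\le Cr^{1+\beta-d/q}$. By (E3) and \eqref{eq:taylor}, $|\Psi((1-\theta)h)|\le Cr^{1+\beta}$. Together with \eqref{eq:gradb} and \eqref{eq:linear}, this proves
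\[
\int_K|\E\hat T_n-T|\,dx\le Cr^{1+\beta-d/q}.
\]
It remains to choose $q>\max(2,1/\zeta)$. \qed

\subsection{Proof of Theorem~\ref{thm:risk}}

The subsample maps are i.i.d., so $\E|\bar T(x)-\E\hat T_n(x)|^2\le m^{-1}\E|\hat T_n(x)-T(x)|^2$. By Theorem~\ref{thm:moment}, for every $T\in\cT_0$,
\begin{equation}\label{eq:decomp}
\E\int_K|\bar T-T|\,dx\le Cr\,m^{-1/2}+\int_K|\E\hat T_n-T|\,dx .
\end{equation}
Now apply Theorem~\ref{thm:bias}. If $m\asymp n^{2\beta/d}$, then $n\asymp N^{d/(d+2\beta)}$, which gives \eqref{eq:rate}. \qed

\subsection{Proof of Theorem~\ref{thm:clt}}

Put $\eta=\kappa\delta/(8d)$ and $a_n=n^{-1/d+\eta}$. Let $K_n$ be the set of $x\in K$ at which
\[
|\E\hat T_n(x)-T(x)|\le a_nn^{-\beta/d}\qquad\text{and}\qquad\E|\hat T_n(x)-T(x)|^{2+\delta}\le a_n^{2+\delta}.
\]
By Theorems~\ref{thm:moment} and~\ref{thm:bias} and Markov's inequality, $|K\setminus K_n|\le Cn^{-\eta/2}$.

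Let $x\in K_n$. We first bound $\Gamma_n(x)$ from below. With probability at least $3/4$, $|\hat T_n(x)-T(x)|\le2a_n$. For a unit vector $e$, the slab
\[
\{y:\ |y-T(x)|\le2a_n,\ |e\cdot(y-\E\hat T_n(x))|\le t\}
\]
has $\nu$-measure at most $Cta_n^{d-1}$. Take $t=c/(na_n^{d-1})=ca_nn^{-d\eta}$ with $c$ small. Then with probability at least $3/4$ the slab contains no data point. Since $\hat T_n(x)$ is a data point, $|e\cdot(\hat T_n(x)-\E\hat T_n(x))|>t$ with probability at least $1/2$. Hence $e^\top\Gamma_n(x)e\ge t^2/2$, that is,
\begin{equation}\label{eq:Gamma}
\|\Gamma_n(x)^{-1/2}\|\le Cn^{d\eta}/a_n .
\end{equation}

The vectors $V_i=\Gamma_n(x)^{-1/2}(\hat T_n^{(i)}(x)-\E\hat T_n(x))$ are i.i.d., with mean zero and identity covariance. They satisfy
\[
m^{-\delta/2}\,\E|V_1|^{2+\delta}\le Cn^{3d\eta-\kappa\delta/2}\to0 .
\]
By Lyapunov's theorem, $m^{-1/2}\sum_iV_i\stackrel{d}{\to}N(0,I)$. By the von Bahr--Esseen inequality with exponent $1+\delta/2$, the same bound gives $m^{-1}\sum_iV_iV_i^\top\to I$ in probability. The normalized bias is
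\[
\sqrt m\,\big|\Gamma_n(x)^{-1/2}(\E\hat T_n(x)-T(x))\big|\le C\sqrt m\,n^{d\eta-\beta/d}\le Cn^{d\eta-\kappa/2}\to0 .
\]
This proves \eqref{eq:clt} and \eqref{eq:hotelling}. The bound on $\hat\Gamma$ follows from $\E\,\mathrm{tr}\,\hat\Gamma(x)\le a_n^2$.

Along powers of two, the measures $|K\setminus K_n|$ are summable. By the Borel--Cantelli lemma, almost every $x\in K$ lies in $K_n$ for all large such $n$. Finally, $\Omega$ is a countable union of compact sets. \qed

\subsection{Proof of Theorem~\ref{thm:two}}

In the first case $\tau\le Cm^{-1/2}\log N\to0$. So \eqref{eq:rate} follows from Theorem~\ref{thm:risk}, Proposition~\ref{prop:two} and the triangle inequality.

In the second case $\tau\le Cm^{-1/2}n^{-\kappa/2}\log n$. Add to the definition of $K_n$ the requirement
\[
\E|\check T_n(x)-\hat T_n(x)|\le a_nm^{-1/2}n^{-\kappa/2}.
\]
By Proposition~\ref{prop:two}, we still have $|K\setminus K_n|\le Cn^{-\eta/2}$. Let $\check V_i$ be defined like $V_i$, with $\check T_n^{(i)}(x)$ in place of $\hat T_n^{(i)}(x)$ and the same centring and scaling. By \eqref{eq:Gamma},
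\[
\E\Big(m^{-1/2}\sum_i|\check V_i-V_i|\Big)\le Cn^{d\eta-\kappa/2}\to0 .
\]
Moreover, $m^{-1}\sum_i|\check V_i-V_i|^2\le(m^{-1/2}\sum_i|\check V_i-V_i|)^2$. So replacing $V_i$ by $\check V_i$ changes both the normalized sum and the sample covariance matrix by $o_P(1)$. Since $\|\Gamma_n(x)\|\le a_n^2$, all conclusions of Theorem~\ref{thm:clt} persist. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

Fix a nonzero $g\in C_c^\infty((0,1)^d)$ and put $\ell=N^{-1/(d+2s)}$. For large $N$, the set $K$ contains $J\ge c\ell^{-d}$ disjoint cubes $x_i+(0,\ell)^d$. For $a\in\{0,1\}^J$, let $T_a$ be the gradient of
\[
\varphi_a(x)=\frac{|x|^2}2+\eps\ell^{2+s}\sum_{i=1}^Ja_i\,g\Big(\frac{x-x_i}\ell\Big).
\]
If $\eps$ is a small constant, then $T_a\in\cT_s$, and $T_a$ maps each cube onto itself. The corresponding target density is $(p/\det\nabla^2\varphi_a)\circ T_a^{-1}$. It is bounded below and differs from $p$ by at most $C\ell^s$.

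Changing one coordinate of $a$ changes this density on one cube only. The Kullback--Leibler divergence between the two laws of the sample is therefore at most $CN\ell^{d+2s}=C$. The two maps differ on that cube by $c\ell^{d+1+s}$ in $L_1$. Assouad's lemma \cite[Theorem 2.12]{Tsy} gives the lower bound $cJ\ell^{d+1+s}\ge c\ell^{1+s}$, which is the first assertion.

For the second assertion we apply the first to the pooled estimator. Averaging is used in a similar way to bound bias from below in \cite{Kamath}. Let $B_n$ be the supremum in question, and let $\gamma=(1+s)/(d+2s)$. Since $d\ge3$, we have $\gamma<1/2$. By \eqref{eq:decomp}, for every $m$,
\[
B_n\ge c(mn)^{-\gamma}-Cr\,m^{-1/2}.
\]
Take $m=\lceil n^{2s/d}(\log n)^L\rceil$ with $L(1/2-\gamma)>1$. The right side is then at least
\[
n^{-(1+s)/d}\big\{c(\log n)^{-L\gamma}-C(\log n)^{1-L/2}\big\},
\]
and the first term in the braces dominates. \qed

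\appendix
\section{Appendix: proof of Proposition~\ref{prop:two}}

We argue conditionally on $Y_1,\dots,Y_n$ until the last step, so that the cells $C_j$ of $\hat T_n$ are fixed. Write $\hat T_n(x)=Y_{j(x)}$, $\check T_n(x)=Y_{k(x)}$ and $\check\varphi=\varphi_{\check\psi}$. Put
\[
\Delta=|\check T_n-\hat T_n|,\qquad\sigma(x)=\check\varphi(x)-(x\cdot Y_{j(x)}-\check\psi_{j(x)})\ge0,\qquad\mathcal E=\int\sigma\,d\mu .
\]
Apply Lemma~\ref{lem:convex} with $\psi=\check\psi$, all indices, and a cube containing $\Omega$. Optimizing over $t$ gives
\begin{equation}\label{eq:A1}
\int_\Omega\Delta\,dx\le C\mathcal E^{1/2}.
\end{equation}
To bound $\mathcal E$, we first bound $\int\sigma\,d\mu^X$ and then compare the two integrals. Let $W'$ be the $\infty$-Wasserstein distance between $\mu$ and $\mu^X$.

\subsection{The basic inequality}

Let $v=\check\varphi-\hat\varphi$ and $\theta=\check\psi-\hat\psi$. Then $v=\sigma-\theta_j$ on $C_j$, and $|\nabla v|=\Delta$ almost everywhere. Let $q$ be the function equal to $n\mu^X(C_j)-1$ on $C_j$, so that $\int q\,d\mu=0$. The optimality of $\check\psi$ gives $\int v\,d\mu^X+n^{-1}\sum_j\theta_j\le0$. Equivalently,
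\begin{equation}\label{eq:A2}
\int\sigma\,d\mu^X\le\sum_j\theta_j\{\mu^X(C_j)-1/n\}=\int(\sigma-v)\,q\,d\mu .
\end{equation}
Since $\tau\le c$, Bernstein's inequality shows that $\|q\|_\infty\le1/4$ with probability at least $1-M^{-2}$.

Integration along rays from $z$ in the convex set $\Omega$ gives
\[
v(z)-\int v\,d\mu=\int_\Omega\nabla v(x)\cdot G(x,z)\,dx,\qquad|G(x,z)|\le C|x-z|^{1-d},
\]
where the kernel $G$ depends only on $\mu$. Hence $\int vq\,d\mu=\int_\Omega\nabla v\cdot V\,dx$, with
\[
V(x)=\sum_j\{\mu^X(C_j)-1/n\}\,G_j(x),\qquad G_j(x)=n\int_{C_j}G(x,z)\,d\mu(z).
\]
For fixed $x$, $V(x)$ is the centred average of the $M$ i.i.d.\ vectors $G_{j(X_i)}(x)$. Since $|C_j|\le C/n$, we have $n\int_{C_j}|G(x,z)|\,d\mu(z)\le Cn^{1-1/d}$.

To bound the second moment $n^{-1}\sum_j|G_j(x)|^2$, split the kernel at $|x-z|=n^{-1/d}$. For the inner part, the second moment is at most the maximum times the mean, hence at most $Cn^{1-1/d}\,n^{-1/d}$. For the outer part, Jensen's inequality gives the bound
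\[
C\int_{\Omega\setminus B(x,n^{-1/d})}|x-z|^{2-2d}dz\le Cn^{1-2/d}\log n .
\]
By Bernstein's inequality, for each $x$ we have $|V(x)|\le L:=Cn^{-1/d}\tau$ with probability at least $1-CM^{-4}$. Therefore $U=\int_\Omega|V|\,1\{|V|>L\}\,dx$ satisfies $\E U\le CM^{-3}$. Since $\Delta\le C$, \eqref{eq:A2} and \eqref{eq:A1} yield, on the event $\|q\|_\infty\le1/4$,
\begin{equation}\label{eq:A3}
\int\sigma\,d\mu^X\le\mathcal E/4+CL\,\mathcal E^{1/2}+CU .
\end{equation}

\subsection{From the empirical source to the true source}

We use Vapnik's relative deviation inequality \cite{AS}. If a class of sets picks out at most $H$ subsets from any $2M$ points, then with probability at least $1-4He^{-M\eps^2/4}$ every set $E$ in the class satisfies $\mu(E)-\mu^X(E)\le\eps\mu(E)^{1/2}$. In that case $\mu(E)\le2\mu^X(E)+\eps^2$.

For a nonempty set $I$ of indices, consider the sets
\[
E_{I,\psi,t}=\bigcup_{j,k\in I}\{x\in C_j:\ x\cdot(Y_k-Y_j)-\psi_k+\psi_j>t\},\qquad\psi\in\R^I,\ t>0 .
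\]
Which of $2M$ given points belong to such a set is decided by the signs of at most $2M|I|$ affine functions of $(\psi,t)\in\R^{|I|+1}$. So this class has $H\le M^{C|I|}$. There are at most $n^{|I|}$ index sets of size $|I|$. By a union bound, with probability at least $1-M^{-2}$,
\[
\mu(E_{I,\psi,t})\le2\mu^X(E_{I,\psi,t})+C|I|\frac{\log M}M\qquad\text{for all }I,\psi,t .
\]
Put $s_i=\sup\{\sigma(x):i\in\{j(x),k(x)\}\}$ and $I_t=\{i:s_i>t\}$. Then $\{\sigma>t\}=E_{I_t,\check\psi,t}$. Integrating over $t$ gives
\begin{equation}\label{eq:A4}
\mathcal E\le2\int\sigma\,d\mu^X+C\frac{\log M}M\sum_{i=1}^ns_i .
\end{equation}

We claim that
\begin{equation}\label{eq:A5}
\frac1n\sum_{i=1}^ns_i\le C(W+W')^2 .
\end{equation}
Let $\pi$ be a coupling of $\mu^X$ and $\mu_n$ that is optimal for the cost $D$. Then $\int|z-x|^2d\pi\le\Lambda^2(W+W')^2$. By complementary slackness, $\pi$ is carried by the monotone set $\check\Gamma$ of pairs $(x,Z_j)$ such that $j$ attains the maximum in $\check\varphi(x)$.

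Take random variables $(X',X,Z)$ with $X'\sim\mu$, $|X'-X|\le W'$ and $(X,Z)\sim\pi$. Let $\varrho(x')$ be the conditional mean of $|Z-X|$ given $X'=x'$, so that $\int\varrho^2d\mu\le\Lambda^2(W+W')^2$. Suppose that $(x_0,z_0)\in\check\Gamma$ has length $\rho=|z_0-x_0|\ge2W'/c_0$. By Lemma~\ref{lem:spread}, $\varrho\ge c_0\rho$ at almost every point of $\Omega$ within distance $c_0\rho/2$ of $(x_0+z_0)/2$. For pairs in the graph of $S$, the same holds with $R$ in place of $\varrho$.

Now fix $x$, write $j=j(x)$ and $k=k(x)$, and choose $x_j$ with $(x_j,Z_j)$ in the support of $\pi$. Since $j$ attains the maximum in $\check\varphi(x_j)$,
\[
\sigma(x)\le(x-x_j)\cdot(Y_k-Y_j)\le4\Lambda\rho^2,\qquad\rho:=\max\{|Z_j-x|,\,|Z_k-x|,\,|Z_j-x_j|\}.
\]
The pair $(x,Z_j)$ lies in the graph of $S$, and the pairs $(x,Z_k)$ and $(x_j,Z_j)$ lie in $\check\Gamma$. Put $f=W+W'+\cM(R+\varrho)$. We have $f(z)\ge c\rho$ whenever $z$ is within distance $W$ of $Z_j$ or $Z_k$. This is clear if $\rho\le W+2W'/c_0$. Otherwise, the longest of the three pairs provides a subset of $B(z,C\rho)$, of volume at least $c\rho^d$, on which $R+\varrho\ge c_0\rho$.

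It follows that $s_i\le Cf(z)^2$ whenever $|z-Z_i|\le W$. Integrating against the coupling $\pi_0$ gives $n^{-1}\sum_is_i\le C\int f^2d\mu$. Now \eqref{eq:A5} follows from the maximal theorem and \eqref{eq:meyers}.

\subsection{Completion of the proof}

By \eqref{eq:A3}, \eqref{eq:A4} and \eqref{eq:A5}, with probability at least $1-2M^{-2}$,
\[
\mathcal E\le\mathcal E/2+CL\,\mathcal E^{1/2}+CU+C\tau^2(W+W')^2 .
\]
On this event, \eqref{eq:A1} gives $\int_\Omega\Delta\,dx\le C\{L+U^{1/2}+\tau(W+W')\}$. On its complement we use $\Delta\le C$. By \eqref{eq:W} and $M\ge n$, we have $\E(W+W')\le Cr_n$. Hence
\[
\E\int_\Omega\Delta\,dx\le C(r_n\tau+M^{-3/2})\le Cr_n\tau,
\]
where the last step uses $r_n\tau\ge M^{-1/2}$. \qed

\end{document}
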